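\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\ind}{ind}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title{Infinitely many shrinking doughnuts in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many pairwise noncongruent closed embedded self-shrinkers in $\R^4$ which are diffeomorphic to $S^1\times S^2$. Palasek recently found, by a computer-assisted argument, one shrinking torus in $\R^3$ besides the Angenent torus. We show that in the next dimension not even finiteness survives. Our shrinkers are mutually isotopic and have symmetry group isomorphic to $O(2)$. Their Morse indices grow exponentially, and their entropies tend from below to twice the entropy of the round sphere. They are obtained by doubling the sphere along a long unknotted helix, and the proof uses no numerical computation.
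\end{abstract}

\maketitle

\section{Introduction}

This paper concerns hypersurfaces which move by homotheties under mean curvature flow. A hypersurface $\Sigma\subset\R^{n+1}$ with position vector $X$, unit normal $\nu$, and mean curvature $H=\dv_\Sigma\nu$ is a \emph{self-shrinker} if
\begin{equation}\label{eq:shrinker}
H=\frac12\langle X,\nu\rangle.
\end{equation}
Such hypersurfaces arise as blow-ups at singularities of the flow \cite{Hu}. The two classical closed embedded examples are the sphere of radius $\sqrt{2n}$ and the doughnut of Angenent \cite{An}, a hypersurface of revolution diffeomorphic to $S^1\times S^{n-1}$.

One would like to know how far topology determines a closed embedded shrinker; see the survey \cite{DLN}. In $\R^3$ the sphere is the only example of genus zero, by a theorem of Brendle \cite{Br}. Among hypersurfaces of revolution, the uniqueness of the Angenent doughnut was conjectured by Kleene and M{\o}ller \cite{KM}. Proofs have just been given by Duan \cite{Du} for $n=2$ and by Perdomo and Wei \cite{PW} for every $n$; see also Peng \cite{Pe}. Without rotational symmetry, uniqueness fails for $n=2$: Palasek \cite{Pa} gave a computer-assisted construction of a second embedded shrinking torus in $\R^3$.

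Two questions remain. Does uniqueness also fail in higher dimensions, and are there at least only finitely many shrinking doughnuts in a given dimension? We answer both for $n=3$ by showing that $\R^4$ contains infinitely many.

\subsection{The main result}

Identify $\R^4$ with $\C^2$. For an integer $m\geq2$, let $G_m\subset O(4)$ be the group generated by the maps
\begin{equation}\label{eq:G}
(z_1,z_2)\mapsto(e^{i\vartheta}z_1,e^{im\vartheta}z_2)\quad(\vartheta\in\R),\qquad \iota(z_1,z_2)=(\bar z_1,\bar z_2).
\end{equation}
These groups are isomorphic to $O(2)$. No two of them are conjugate, because their identity components act with different weights.

\begin{theorem}\label{thm:main}
For every sufficiently large integer $m$ there is a smooth closed embedded self-shrinker $\Sigma_m\subset\R^4$, diffeomorphic to $S^1\times S^2$, with the following properties.
\begin{enumerate}
\item An isometry of $\R^4$ preserves $\Sigma_m$ if and only if it belongs to $G_m$.
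\item The hypersurface $\Sigma_m$ is isotopic to the boundary of a tubular neighborhood of a round circle.
\item As $m\to\infty$, the $\Sigma_m$ converge as varifolds to the sphere of radius $\sqrt6$ with multiplicity two.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor:infinite}
There are infinitely many pairwise noncongruent closed embedded self-shrinkers in $\R^4$ which are diffeomorphic to the Angenent doughnut and are not hypersurfaces of revolution.
\end{cor}

Note that $\Sigma_m$ encloses a copy of $S^1\times B^3$, whereas the Angenent doughnut encloses $B^2\times S^2$. These are the two analogues in $\R^4$ of the solid torus.

\subsection{Index and curvature}

The shrinker $\Sigma_m$ consists of two sheets close to the sphere, joined by one thin neck which follows a closed helix. The cross-section of the neck is close to a catenoid with waist radius $\sqrt6\,\tau_m$, where
\begin{equation}\label{eq:tau-intro}
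\log(1/\tau_m)=\Lambda_*m+O(\sqrt m).
\end{equation}
The constant $\Lambda_*>0$ is the maximum of the explicit function $\Lambda$ in \eqref{eq:Lambda}, and we write $a_*$ for the point where it is attained.

Equation \eqref{eq:shrinker} in $\R^4$ is the Euler--Lagrange equation of the Gaussian area
\[
F(\Sigma)=(4\pi)^{-3/2}\int_\Sigma e^{-|X|^2/4}\,dA.
\]
We denote by $\ind(\Sigma)$ the Morse index of a closed shrinker as a critical point of $F$, and by $A$ the second fundamental form.

\begin{theorem}\label{thm:index}
There is a constant $C$ such that, for all large $m$,
\[
\frac{1}{C\tau_m}\leq\max_{\Sigma_m}|A|\leq\frac{C}{\tau_m},\qquad \frac{m}{C\tau_m}\leq\ind(\Sigma_m)\leq\frac{Cm}{\tau_m}.
\]
\end{theorem}

\subsection{Entropy}

The entropy $\lambda(\Sigma)$ is the supremum of $F$ over all translates and dilates of $\Sigma$. For a closed shrinker the supremum is $F(\Sigma)$ \cite[Section~7]{CM}. The round sphere in $\R^4$ has entropy $\lambda_3=2\sqrt\pi\,(3/(2e))^{3/2}<\frac32$.

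\begin{theorem}\label{thm:entropy}
As $m\to\infty$,
\[
\lambda(\Sigma_m)=\lambda_3\big(2-(\sin a_*+o(1))\,m\tau_m^2\big).
\]
\end{theorem}

In $\R^3$, embedded shrinkers with bounded genus and entropy form a smoothly compact set \cite{CM2}. Theorems~\ref{thm:main}, \ref{thm:index}, and~\ref{thm:entropy} show that this has no analogue in $\R^4$, even for closed shrinkers in one isotopy class.

\begin{cor}
Consider the closed embedded self-shrinkers in $\R^4$ which are isotopic to a tube about a circle and have entropy less than $2\lambda_3$. Their curvatures and indices are unbounded, and their entropies take infinitely many values.
\end{cor}

\subsection{Relation to previous work}

The closest result is that of Palasek \cite{Pa}. Theorem~\ref{thm:main} replaces a single additional example by infinitely many and needs no computer, but it concerns $\R^4$ and does not imply the theorem of \cite{Pa}. We do not determine the number of shrinking tori in $\R^3$, and we leave the case $n\geq4$ open. Our construction needs an unknotted sphere of codimension two in $S^n$ which has large volume and is an orbit of a group of rotations, and we have such spheres only for $n=3$.

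Closed embedded shrinkers of other topological types in higher dimensions were found by McGrath \cite{Mc} and Riedler \cite{Ri} through reductions to ordinary differential equations. Kapouleas and Zou \cite{KZ} doubled the shrinking sphere in $\R^4$ by placing $m^2$ three-dimensional catenoids at points of a Clifford torus. Their shrinkers are connected sums of $m^2-1$ copies of $S^1\times S^2$, so each topological type occurs once. For minimal hypersurfaces of round spheres, infinite families of a fixed topological type go back to Hsiang \cite{Hs}, by a different mechanism. Circle actions with weights $(p,q)$ were used by Wang \cite{Wa} in a min--max construction of Seifert fibered minimal hypersurfaces in $S^4$. Zhang \cite{Zh} lifted high-genus doublings from a quotient by a circle.

Our method belongs to the doubling constructions begun by Kapouleas and Yang \cite{KY}. We take three ideas from the linearized doubling of Kapouleas \cite{Ka} and Kapouleas--McGrath \cite{KMc}: the sheets are described by a singular solution of the Jacobi equation, this solution is compared with its rotational average, and the size and position of the necks come from matching and balancing conditions. The stability of the two solid tori bounded by a Clifford torus, on which we rely in Lemma~\ref{lem:ode}, also underlies \cite{KZ}. What we add is the observation that one long neck can do the work of many short ones, so that the topology stays fixed. Since the orbit space collapses as $m\to\infty$, we prove all the gluing estimates directly.

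\subsection{Strategy of the proofs}

After rescaling to the unit sphere $S^3$, the Jacobi operator of the round shrinker is $\Delta+6$. Let $\gamma$ be the orbit of $(\cos a,\sin a)\in S^3$ under $G_m$. It is a $(1,m)$ torus knot, hence unknotted, and its length is comparable to $m$. The solution of $(\Delta+6)\Phi=2\pi\delta_\gamma$ behaves like $\log\rho+R$ at distance $\rho$ from $\gamma$. For $a$ near $\pi/4$ we show that $R\approx m\Lambda(a)$ is large and positive. The graphs of $\pm\tau\Phi$ then match a catenoid of waist $\tau=2e^{-R}$ along $\gamma$. The resulting hypersurface is the double of a solid torus.

The error of this approximate solution is exponentially small in $m$, while the collapse of the orbit space costs only powers of $m$. Crude estimates therefore suffice to solve the equation up to a one-dimensional obstruction, which corresponds to moving the neck. The first variation formula shows that the obstruction has the sign of $\Lambda'(a)+O(m^{-1/2})$, so it vanishes for some $a$ near $a_*$.

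\subsection{Organization}

In \S\ref{sec:equivariant} we pass to the orbit space, and in \S\ref{sec:green} we estimate $\Phi$. The equation is solved modulo the obstruction in \S\ref{sec:functional}, and the obstruction is removed in \S\ref{sec:balancing}. Theorems~\ref{thm:main} and~\ref{thm:entropy} are proved in \S\ref{sec:geometry}, and Theorem~\ref{thm:index} in \S\ref{sec:index}.

\section{Equivariant formulation}\label{sec:equivariant}

\subsection{The weighted cylinder}

We identify $S^3\times\R$ with $\R^4\setminus\{0\}$ by $(z,t)\mapsto\sqrt6\,e^tz$. From now on all metric quantities refer to the product metric of $S^3\times\R$. Then
\begin{equation}\label{eq:area}
F(\Sigma)=\frac{\lambda_3}{2\pi^2}\,\cA(\Sigma),\qquad \cA(\Sigma)=\int_\Sigma e^{f(t)}dA,\qquad f(t)=3t-\frac32(e^{2t}-1)=-3t^2+O(t^3).
\end{equation}
Write the unit normal as $\nu=\nu'+\nu_t\partial_t$, with $\nu'$ tangent to $S^3$, and put $\cH=\dv_\Sigma\nu+f'(t)\nu_t$. The self-shrinkers are the solutions of $\cH=0$. For every closed hypersurface and every vector field $Y$,
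\begin{equation}\label{eq:first}
\int_\Sigma\big(\dv Y-\langle\nabla_\nu Y,\nu\rangle+Y(f)\big)e^fdA=\int_\Sigma\cH\,\langle Y,\nu\rangle\,e^fdA.
\end{equation}
For the graph $t=\pm V(z)$, oriented so that $\pm\nu_t>0$, we have
\begin{equation}\label{eq:graph}
-\cH=\dv\frac{\nabla V}{\sqrt{1+|\nabla V|^2}}\mp\frac{f'(\pm V)}{\sqrt{1+|\nabla V|^2}}=(\Delta+6)V+\mathcal Q_\pm(V).
\end{equation}
Here $\mathcal Q_\pm(V)$ is a sum of contractions of $V^2$, $V\,\nabla V\otimes\nabla V$, and $\nabla V\otimes\nabla V\otimes\nabla^2V$, with coefficients which are smooth in $(V,\nabla V)$.

\subsection{The averaged equation}

Write $z=(e^{i\alpha}\cos\theta,e^{i\beta}\sin\theta)$ with $0\leq\theta\leq\pi/2$, and put $p=\sin\theta\cos\theta$. For a function $u$ of $\theta$ alone,
\[
\Delta u=p^{-1}(pu')',\qquad \int_{S^3}u=4\pi^2\int_0^{\pi/2}up\,d\theta.
\]
Let $y$ be the solution of $(py')'+6py=0$ which is regular at $\theta=0$ and has $y(0)=1$. It is the Legendre function of degree $(\sqrt7-1)/2$ evaluated at $\cos2\theta$, and it is smooth on $S^3\setminus\{z_1=0\}$. The function $\tilde y(\theta)=y(\pi/2-\theta)$ solves the same equation, so $\omega=p(y\tilde y'-y'\tilde y)$ is constant.

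\begin{lem}\label{lem:ode}
The function $y$ has a first zero $\theta_1\in(\pi/4,\pi/3)$, and $y'<0$ on $(0,\theta_1]$. Moreover $\omega>0$. On $I=(\pi/2-\theta_1,\theta_1)$ the function
\begin{equation}\label{eq:Lambda}
\Lambda(a)=\omega^{-1}y(a)\tilde y(a)\sin a
\end{equation}
is positive and has exactly one critical point $a_*$, which is a nondegenerate maximum.
\end{lem}

\begin{proof}
The equation shows that $y'<0$ up to and including the first zero. The function $\zeta=\cos2\theta$ satisfies $\Delta\zeta=-8\zeta$. A first zero $\theta_1\leq\pi/4$ would give the contradiction
\[
0\geq(py'\zeta)(\theta_1)=2\int_0^{\theta_1}y\zeta p\,d\theta>0.
\]
Next, $\zeta$ is uniformly distributed in $[-1,1]$ and $|\nabla\zeta|^2=4(1-\zeta^2)$. Hence the Rayleigh quotient of $\zeta+\frac12$ on $\{\theta<\pi/3\}$ is
\[
\int_{-1/2}^14(1-\zeta^2)\,d\zeta\Big/\int_{-1/2}^1(\zeta+\tfrac12)^2d\zeta=4<6.
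\]
So $\Delta+6$ has no positive solution on this domain, and $\theta_1<\pi/3$. Evaluating $\omega$ at $\pi/4$ gives $\omega>0$.

On $I\subset(\pi/6,\pi/3)$ the function $v=y'/y$ satisfies
\[
v'=-6-v^2-2v\cot2\theta\leq-6+\cot^22\theta<0.
\]
Thus $\log y$, $\log\tilde y$, and $\log\sin$ have negative second derivatives on $I$, and so does $\log\Lambda$. Since $\Lambda$ vanishes at both ends of $I$, the last assertion follows.
\end{proof}

\subsection{Conventions}

We fix an interval $J=[a_-,a_+]\subset I$ with $a_-<a_*<a_+$. Throughout, $a\in J$ and $m$ is large. Positive constants $C,c$ and the symbols $O(\cdot)$, $o(\cdot)$ are uniform in $m$ and $a$. We write
\[
b\lesssim b'\quad\text{or}\quad b=\cO(b')\qquad\text{if}\qquad|b|\leq m^Cb'.
\]
Thus $\cO$ allows the loss of a power of $m$, and $O$ does not. The word \emph{invariant} refers to $G_m$.

\subsection{Coordinates on the orbit space}

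The orbits of the circle in \eqref{eq:G} with $0<\theta<\pi/2$ are labelled by $\theta$ and $\psi=\beta-m\alpha\in\R/2\pi\Z$. They have length $2\pi\ell(\theta)$, where
\[
\ell=(\cos^2\theta+m^2\sin^2\theta)^{1/2}.
\]
Since $|\nabla\psi|=\ell/p$, the quotient metric is $d\theta^2+(p/\ell)^2d\psi^2$. On the strip $\pi/12\leq\theta\leq5\pi/12$ we put
\[
\varepsilon=\frac{p(a)}{\ell(a)},\qquad e^{\sigma}=\frac{p}{\varepsilon\ell},\qquad x_1=\int_a^\theta e^{-\sigma}d\theta,\qquad x_2=\varepsilon\psi\in\R/2\pi\varepsilon\Z.
\]
Note that $c/m\leq\varepsilon\leq C/m$. The quotient metric is now $e^{2\sigma}|dx|^2$, and for invariant functions
\begin{equation}\label{eq:laplace}
d\mathrm{vol}=2\pi\ell e^{2\sigma}dx,\qquad \Delta=e^{-2\sigma}\big(\Delta_x+(\partial_1\log\ell)\,\partial_1\big).
\end{equation}
On the strip $\ell/m\to\sin\theta$ smoothly. Hence $\sigma$ and $\log(\ell/m)$ are functions of $x_1$ whose derivatives of every order are bounded uniformly in $m$ and $a$, and $\sigma=0$ at $x_1=0$. The map $\iota$ acts by $x_2\mapsto-x_2$. For an invariant hypersurface over the strip, $\cH$ is the mean curvature of its quotient in the metric $e^{2\sigma}|dx|^2+dt^2$ plus the normal derivative of $f+\log\ell$.

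Let
\[
\gamma=\{x=0\}=\{(e^{i\alpha}\cos a,e^{im\alpha}\sin a):\alpha\in\R\},
\]
and let $\rho=|x|$, where we take $|x_2|\leq\pi\varepsilon$. For $0<b\leq\varepsilon$, the set $\{\rho<b\}$ is a tubular neighborhood of $\gamma$ with coordinates $(x,\alpha)$. We write $\{\rho\geq b\}$ for its whole complement in $S^3$.

\section{The Green's function of the helix}\label{sec:green}

The eigenvalues of $-\Delta$ on $S^3$ are $k(k+2)$, so $\Delta+6$ is invertible. The space $W^{2,12/7}(S^3)$ embeds in $C^{0,1/4}$ and in $H^1$, and therefore
\begin{equation}\label{eq:Lq}
\|w\|_{C^{0,1/4}(S^3)}+\|w\|_{H^1(S^3)}\leq C\|(\Delta+6)w\|_{L^{12/7}(S^3)}.
\end{equation}
Let $\Phi$ be the solution of $(\Delta+6)\Phi=2\pi\delta_\gamma$, where $\delta_\gamma$ is arclength measure on $\gamma$. It is invariant, and it is smooth away from $\gamma$. We approximate it by the sum of
\[
\Phi_0(\theta)=\frac{\ell(a)}{\omega}\,y(\min(\theta,a))\,\tilde y(\max(\theta,a))\qquad\text{and}\qquad P(x)=\log\big|1-e^{(-|x_1|+ix_2)/\varepsilon}\big|.
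\]
By Lemma~\ref{lem:ode} and the definition of $\omega$,
\begin{equation}\label{eq:Phi0}
\Phi_0\geq\Phi_0(a)=m\Lambda(a)+O(1),\qquad|\Phi_0|+|\Phi_0'|\leq Cm,\qquad\Phi_0'(a+)-\Phi_0'(a-)=\varepsilon^{-1}.
\end{equation}
The function $P$ is a fixed function of $x/\varepsilon$ with one logarithmic singularity, and it decays exponentially in $|x_1|/\varepsilon$ together with its gradient. Hence
\begin{equation}\label{eq:Pnear}
P=\log(\rho/\varepsilon)+O(m\rho),\qquad\nabla_xP=x/\rho^2+O(m)\qquad\text{for }\rho\leq\varepsilon,
\end{equation}
and $|P|\leq C$ for $\rho\geq\varepsilon$. By scaling and \eqref{eq:laplace}, the following integrals over the strip satisfy
\begin{equation}\label{eq:Pint}
\int(|P|+|\nabla P|)^q\,d\mathrm{vol}\leq C_qm^{q-1}\quad(1\leq q<2),\qquad\int_{\rho\geq\varepsilon}(|P|+|\nabla P|)^2d\mathrm{vol}\leq Cm.
\end{equation}
We fix a smooth function $0\leq\chi(\theta)\leq1$ which is supported in $(\pi/12,5\pi/12)$ and equals $1$ on $[\pi/8,3\pi/8]$.

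\begin{proposition}\label{prop:green}
The function $\Phi$ has the following properties.
\begin{enumerate}
\item We have $\Phi=\Phi_0+\chi P+w$ with $\|w\|_{C^{0,1/4}}+\|w\|_{H^1}\leq C\sqrt m$.
\item There is a number $R=\Phi_0(a)+O(\sqrt m)$, depending continuously on $a$, such that for each $k\geq0$
\[
|\nabla_x^k(\Phi-\log\rho-R)|\lesssim\rho^{1/4-k}\qquad\text{for }0<\rho\leq\varepsilon/2.
\]
\item Put
\begin{equation}\label{eq:tau}
\tau=2e^{-R},\qquad\delta=\tau^{2/3}.
\end{equation}
Then $1\leq\Phi\leq Cm$ on $\{\rho\geq\delta\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since
\[
P=\frac12\log\Big(2\cosh\frac{x_1}\varepsilon-2\cos\frac{x_2}\varepsilon\Big)-\frac{|x_1|}{2\varepsilon},
\]
the distribution $\Delta_xP$ is $2\pi$ times the point mass at $0$ minus $\varepsilon^{-1}$ times length measure on $\{x_1=0\}$. By \eqref{eq:Phi0}, the second term is cancelled by $(\Delta+6)\Phi_0$. So by \eqref{eq:laplace}, $(\Delta+6)w$ is a function which is supported in the strip and bounded by $C(|P|+|\nabla P|)$. Its $L^{12/7}$ norm is at most $Cm^{5/12}$ by \eqref{eq:Pint}, and \eqref{eq:Lq} gives (1).

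The invariant function $w$ is constant on $\gamma$. Put $R=\Phi_0(a)-\log\varepsilon+w|_\gamma$. For $k=0$ and $\rho\leq\varepsilon$, the estimate in (2) follows from (1), \eqref{eq:Phi0}, and \eqref{eq:Pnear}. By \eqref{eq:laplace}, the $k$th derivatives of $(\Delta+6)(\Phi-\log\rho-R)$ are $\cO(\rho^{-1-k})$. Interior estimates on dyadic annuli now give the estimate for all $k$. For fixed $m$, the case $k=0$ exhibits $R$ as a uniform limit, as $x\to0$, of the continuous functions $a\mapsto\Phi(x)-\log|x|$. Hence $R$ is continuous.

On $\{\rho\geq\delta\}$ we have $C\geq\chi P\geq\log\delta-C\geq-\frac23R-C$. Therefore
\[
Cm\geq\Phi\geq\tfrac13m\Lambda(a)-C\sqrt m,
\]
which proves (3), because $\Lambda$ has a positive minimum on $J$.
\end{proof}

In particular
\begin{equation}\label{eq:logtau}
\log(1/\tau)=m\Lambda(a)+O(\sqrt m).
\end{equation}
It follows that $\log(1/\tau)\lesssim1$, and that $\cO(\tau^b)=o(1)$ for every fixed $b>0$. We use both facts without further comment.

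\section{Functional setting}\label{sec:functional}

\subsection{The approximate solution}

Let $M=M_+\cup M_-$ be the union of two copies of $\{\rho\geq\tau\}$ along their boundaries. Near the common boundary we use the coordinates $(s,\phi,\alpha)$ given by
\[
x=\rho\,e_\phi,\qquad e_\phi=(\cos\phi,\sin\phi),\qquad\rho=\tau\cosh s,\qquad\pm s\geq0\text{ on }M_\pm.
\]
They make $M$ a closed smooth manifold with an action of $G_m$. In these coordinates, invariant functions depend only on $(s,\phi)$ and are even in $\phi$. In Euclidean $(x,t)$-space, the catenoid of waist $\tau$ and its unit normal are
\[
X_{\rm cat}=(\tau\cosh s\;e_\phi,\ \tau s),\qquad\nu_{\rm cat}=(-\sech s\;e_\phi,\ \tanh s).
\]
Its Jacobi operator, multiplied by $\rho^2$, is
\[
\cL_0=\partial_s^2+\partial_\phi^2+2\sech^2s.
\]

Fix a smooth nondecreasing function $\xi$ which vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Let $\xi_b=\xi(\rho/b)$, extended by $1$ to $\{\rho\geq2b\}$. On $M_\pm$ we define
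\[
U=(1-\xi_\delta)\tau|s|+\xi_\delta\tau\Phi,\qquad X_0(z)=(z,\pm U(z)),\qquad N=(1-\xi_\delta)\nu_{\rm cat}\pm\xi_\delta\partial_t.
\]
For an invariant function $u$ on $M$ we put $X_u=X_0+uN$. Near $\gamma$ the sum is taken in the coordinates $(x,t)$, with $\alpha$ fixed. On $\{\rho\geq2\delta\}$ the image of $X_u$ consists of the graphs $t=\pm(\tau\Phi+u)$. We choose the normal of $X_u$ on the side of $N$.

\subsection{Norms and spaces}

Let $r_0=m^{-2}$ and $r=(1-\xi_{2r_0})\rho+4r_0\xi_{2r_0}$. Thus $r=\rho$ on $\{\rho\leq2r_0\}$, and $r$ is comparable to $r_0$ elsewhere. On $\{\rho\leq2r_0\}\subset M$ we take H\"older norms with respect to $ds^2+d\phi^2$, and on $\{\rho\geq r_0\}$ with respect to $r_0^{-2}g_{S^3}$. For invariant functions the two are uniformly equivalent on the overlap.

We denote the resulting $C^{k,1/2}$ norm by $\|\cdot\|_k$, and the spaces of invariant functions with $k=2$ and $k=0$ by $\mathcal X$ and $\mathcal Y$. We write $u=\cO_k(h)$ on a region if, at each point of the region, the $C^{k,1/2}$ norm of $u$ on the part of the region within unit distance is $\cO(h)$.

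We have $|s|=\log(2\rho/\tau)+O(\tau^2/\rho^2)$, with the same bound for derivatives when $\rho\geq2\tau$, and $\log(2/\tau)=R$. Hence Proposition~\ref{prop:green} gives, for each $k$,
\begin{equation}\label{eq:match}
\Phi-|s|=\cO_k(\tau^{1/6})\quad\text{on }\{\delta\leq\rho\leq4\delta\},\qquad\Phi=\cO_k(1)\quad\text{on }\{\rho\geq\delta\}.
\end{equation}
Since $\sech s\leq\tau^{1/3}$ for $\rho\geq\delta$, it follows that
\begin{equation}\label{eq:close}
X_0-X_{\rm cat}=\cO_k(\tau^{7/6}),\qquad N-\nu_{\rm cat}=\cO_k(\tau^{1/3})\qquad\text{on }\{\rho\leq4\delta\}.
\end{equation}
Finally, $\rho\partial_\rho=\coth s\,\partial_s$, and $\sech^2s=\tau^2/\rho^2\leq\rho$ for $\rho\geq\delta$. By \eqref{eq:laplace}, every $v=\cO_2(1)$ therefore satisfies
\begin{equation}\label{eq:overlap}
r^2(\Delta+6)v-\cL_0v=\cO_0(\rho)\qquad\text{on }\{\delta\leq\rho\leq2r_0\}.
\end{equation}

\subsection{The bounds}

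Let $\cF(u)=-r^2\cH(X_u)$ and $\cL=D\cF(0)$.

\begin{lem}\label{lem:bounds}
On the ball $\|u\|_2\leq\tau^{13/12}$ of $\mathcal X$, the map $\cF$ is smooth with values in $\mathcal Y$, and
\[
\|\cF(0)\|_0\lesssim\tau^{7/6},\qquad\|D^2\cF(u)\|\lesssim\tau^{-1}.
\]
If $\|v\|_2\lesssim1$, then
\[
\cL v=\cL_0v+\cO_0(\tau^{1/6})\ \text{ on }\{\rho\leq4\delta\},\qquad\cL v=r^2(\Delta+6)v+\cO_0(\tau^{1/6})\ \text{ on }\{\rho\geq2\delta\}.
\]
\end{lem}

\begin{proof}
Consider a point with $\rho=\rho_1\leq4\delta$, and dilate the coordinates $(x,t)$ by $\rho_1^{-1}$ about its image. On a unit neighborhood in $(s,\phi)$, the dilated catenoid is a uniformly nondegenerate immersion with uniformly bounded derivatives. The dilated metric is Euclidean up to $O(\rho_1)$, and the dilated function $f+\log\ell$ is constant up to $O(\rho_1)$, in every $C^k$ norm. Thus $\rho_1\cH$ is a smooth function of the $2$-jet of the dilated immersion, and this function differs from the Euclidean mean curvature by $O(\rho_1)$ with all its derivatives.

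By \eqref{eq:close}, the dilate of $X_u$ is the dilated catenoid plus
\[
\cO_2(\tau^{7/6}/\rho_1)+(u/\rho_1)\big(\nu_{\rm cat}+\cO_2(\tau^{1/3})\big),
\]
which is small because $\rho_1\geq\tau$. Taylor's formula gives three conclusions near the given point. First, $\cF(0)=\cO_0(\rho_1^2+\tau^{7/6})$, where $\rho_1^2\leq16\tau^{4/3}$. Second, the coefficients of $\cL-\cL_0$ are $\cO_0(\rho_1+\tau^{7/6}/\rho_1+\tau^{1/3})$. Third, $D^2\cF=\cO(\rho_1^{-1})$. This proves the assertions on $\{\rho\leq4\delta\}$.

On $\{\rho\geq2\delta\}$, equation \eqref{eq:graph} gives
\[
\cF(u)=r^2(\Delta+6)u+r^2\mathcal Q_\pm(\tau\Phi+u).
\]
Here $\tau\Phi+u=\cO_2(\tau)$, and each derivative on $S^3$ costs a factor $r^{-1}$. The last term is therefore $\cO_0(\tau^2+\tau^3/r^2)=\cO_0(\tau^{5/3})$. In the same way, its first and second derivatives with respect to $u$ are $\cO(\tau^{2/3})$ and $\cO(\tau^{-1/3})$.
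\end{proof}

\subsection{The approximate inverse}

The kernel of $\cL_0$ contains
\[
j_0=\tanh s,\qquad j_1=1-s\tanh s,\qquad j=\sech s\cos\phi.
\]
Only $j$ will produce an obstruction. Fix a nonzero smooth function $Z_0(s)\geq0$ supported in $|s|<1$, and put $Z=Z_0(s)\cos\phi$. We write $(u,v)=\int uv\,ds\,d\phi$. Then $(Z,j)>0$.

\begin{lem}\label{lem:catenoid}
Let $S\geq1$ and $b\in\R$. Let $h\in C^{0,1/2}(\R\times S^1)$ be even in $\phi$ and supported in $|s|\leq S$. There are $\mu\in\R$ and a function $v$, even in $\phi$, which depend linearly on $(h,b)$ and satisfy
\[
\cL_0v-\mu Z=h,\qquad(v,Z)=b,\qquad\|v\|_{C^{2,1/2}(|s|\leq S)}+|\mu|\leq CS^2\big(\|h\|_{C^{0,1/2}}+|b|\big).
\]
\end{lem}

\begin{proof}
Let $\bar h(s)$ be the mean of $h$ in $\phi$. The function
\[
\bar v(s)=\int_0^s\big(j_0(s)j_1(s')-j_1(s)j_0(s')\big)\bar h(s')\,ds'
\]
solves $\cL_0\bar v=\bar h$, and $|\bar v|\leq CS^2\sup|h|$ for $|s|\leq S+1$.

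For $D=\partial_s+\tanh s$ we have $D^*D=-\partial_s^2-2\sech^2s+1$ and $DD^*=-\partial_s^2+1$. Hence $D^*D\geq1$ on the orthogonal complement of $\ker D=\R\sech s$ in $L^2(\R)$. On the mode $\cos k\phi$, the operator $-\cL_0$ acts as $D^*D+k^2-1$. So $-\cL_0\geq1$ on the functions in $L^2$ which are even in $\phi$, have zero mean in $\phi$, and are orthogonal to $j$.

With $\mu=-(h,j)/(Z,j)$, the function $h-\bar h+\mu Z$ belongs to this space. It therefore equals $\cL_0v'$ for some $v'$ with $\|v'\|_{L^2}\leq C\sqrt S\sup|h|$. Let $v$ be the sum of $\bar v+v'$ and the multiple of $j$ for which $(v,Z)=b$. Interior estimates give the stated bound.
\end{proof}

\begin{proposition}\label{prop:linear}
The operator
\[
\mathcal T\colon\mathcal X\times\R\to\mathcal Y\times\R,\qquad\mathcal T(u,\mu)=\big(\cL u-\mu Z,\ (u,Z)\big)
\]
is invertible, and $\|\mathcal T^{-1}\|\lesssim1$.
\end{proposition}

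\begin{proof}
Let $\|h\|_0+|b|\leq1$. We construct an approximate solution of $\mathcal T(u,\mu)=(h,b)$ by solving first on the catenoid and then on the two sheets.

Put $\hat\xi=1-\xi_{r_0}$. Apply Lemma~\ref{lem:catenoid} to $(\hat\xi h,b)$ with $\tau\cosh S=2r_0$. Since $S\leq Cm$, we obtain $v=\cO_2(1)$ on $\{\rho\leq2r_0\}$ and $\mu=\cO(1)$. The restrictions to $M_\pm$ of
\[
\xi_\delta\big(r^{-2}h-(\Delta+6)(\hat\xi v)\big)
\]
extend by zero to functions $h_\pm$ on $S^3$. We claim that $r^2h_\pm=\cO_0(r)$. On $\{\delta\leq\rho\leq r_0\}$ this follows from $h=\cL_0v$ and \eqref{eq:overlap}. On $\{\rho\geq r_0/2\}$ it holds because $r^{-1}\lesssim1$ there.

In particular $|h_\pm|\lesssim r^{-1}$, so $\|h_\pm\|_{L^{12/7}}\lesssim1$. Let $w_\pm$ solve $(\Delta+6)w_\pm=h_\pm$ on $S^3$. These functions are invariant, and we denote by $c_\pm$ their values on $\gamma$. By \eqref{eq:Lq} and interior Schauder estimates at scale $r$,
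\begin{equation}\label{eq:wpm}
c_\pm=\cO(1),\qquad w_\pm-c_\pm=\cO_2(r^{1/4})\quad\text{on }\{\rho\geq\delta\}.
\end{equation}

It remains to continue the constants $c_\pm$ across the neck. Put $c_0=(c_+-c_-)/2$ and $c_1=(c_++c_-)/2$, and define on $M_\pm$
\[
W=(1-\xi_\delta)(c_0j_0+c_1j_1)+\xi_\delta(w_\pm-c_1\Phi),\qquad u=\hat\xi v+W.
\]
Then $\|u\|_2\lesssim1$. Also $(u,Z)=b$, because $W$ is independent of $\phi$ on the support of $Z$.

On $\{\delta\leq\rho\leq4\delta\}$, both $c_0j_0+c_1j_1$ and $w_\pm-c_1\Phi$ equal $c_\pm-c_1|s|+\cO_2(\tau^{1/6})$, by \eqref{eq:match} and \eqref{eq:wpm}. Hence $\cL_0u-\mu Z=h+\cO_0(\tau^{1/6})$ on $\{\rho\leq4\delta\}$. On $\{\rho\geq2\delta\}$ we have $r^2(\Delta+6)u=h$ and $Z=0$. Lemma~\ref{lem:bounds} now gives
\[
\|\cL u-\mu Z-h\|_0\lesssim\tau^{1/6}.
\]

The map $(h,b)\mapsto(u,\mu)$ is linear, so a Neumann series turns it into a right inverse of $\mathcal T$ of norm $\cO(1)$. The operator $\cL$ is joined to $\Delta_M-1$, for any invariant metric on $M$, by a segment of invariant elliptic operators. Hence $\cL$ and $\mathcal T$ have Fredholm index zero, and the right inverse is an inverse.
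\end{proof}

\subsection{The solution modulo the obstruction}

\begin{proposition}\label{prop:nonlinear}
For large $m$ and every $a\in J$, there is a unique pair $(u,\mu)\in\mathcal X\times\R$ such that
\[
\cF(u)=\mu Z,\qquad(u,Z)=0,\qquad\|u\|_2\leq\tau^{13/12}.
\]
The function $u$ is smooth and satisfies $\|u\|_2\lesssim\tau^{7/6}$. For fixed $m$, the number $\mu$ is a continuous function of $a$.
\end{proposition}

\begin{proof}
The equations say that $(u,\mu)=\mathcal T^{-1}(\cL u-\cF(u),0)$. By Lemma~\ref{lem:bounds} and Proposition~\ref{prop:linear}, the right side has norm $\cO(\tau^{7/6})$ at $u=0$ and Lipschitz constant $\cO(\tau^{1/12})$ on the given ball. The contraction principle gives existence, uniqueness, and the bound. Smoothness follows from elliptic regularity.

Fix $m$. The number $\tau$, and the function $\Phi$ away from $\gamma$, vary continuously with $a$. For nearby values of $a$ we can thus identify the manifolds $M$ equivariantly so that all the data vary continuously in $C^\infty$. The linearized system at the solution is a small perturbation of $\mathcal T$, so it is invertible. The implicit function theorem therefore continues the solution continuously to nearby $a$. The continuation stays in the ball of uniqueness, so it is the solution found above.
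\end{proof}

We write $\Sigma(a)$ for the immersion $X_u$ given by the proposition. On $\{\rho\leq4\delta\}$ we have $X_u-X_{\rm cat}=\cO_2(\tau^{7/6})$. After the dilation in the proof of Lemma~\ref{lem:bounds}, the immersion and the metric differ from their models by $\cO(\tau^{7/6}/\rho+\rho)=\cO(\tau^{1/6}\sech s)$. Hence on this region
\begin{equation}\label{eq:neck}
\begin{gathered}
\nu=\nu_{\rm cat}+\cO(\tau^{1/6}\sech s),\qquad|A|=\big(\sqrt2+\cO(\tau^{1/6})\big)\frac{\tau}{\rho^2},\\
dA=2\pi\ell(a)\rho^2\big(1+\cO(\tau^{1/6})\big)\,ds\,d\phi.
\end{gathered}
\end{equation}
Here vectors in the quotient are identified with their horizontal lifts, and $dA$ has been integrated along the orbits. For $|A|$ we also used that the components of $A$ involving the direction of the orbit are bounded, because the generator $K$ of the circle action satisfies $|\nabla K|\leq C|K|$ on the strip. On $\{\rho\geq2\delta\}$ the two sheets are graphs
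\begin{equation}\label{eq:sheets}
t=\pm V_\pm,\qquad V_\pm=\tau\Phi+\cO_2(\tau^{7/6}).
\end{equation}
Everywhere on $\Sigma(a)$ we have $|t|\lesssim\tau$ and $|\nu'|\lesssim\tau/r$. Moreover $\int r^{-2}dA\lesssim1$.

\section{The balancing condition}\label{sec:balancing}

We find the sign of $\mu$ by testing \eqref{eq:first} with
\[
Y=\eta(\theta)\,\partial_\theta,\qquad\eta=\chi/p.
\]
This field does not depend on $m$ or $a$. It satisfies $Y(f)=0$, and $\dv Y=\chi'/p$ vanishes for $\pi/8\leq\theta\leq3\pi/8$. Since $Y$ is a gradient, $B=\nabla Y$ is a symmetric bilinear form on $S^3$. The left side of \eqref{eq:first} is
\[
\cV(a)=\int_{\Sigma(a)}\big(\dv Y-B(\nu',\nu')\big)e^fdA.
\]
On the right side we insert $\cH=-\mu r^{-2}Z$ and \eqref{eq:neck}, which gives
\begin{equation}\label{eq:mu}
\cV(a)=2\pi\ell(a)\eta(a)\big((Z,j)+o(1)\big)\mu.
\end{equation}
Thus $\mu$ has the sign of $\cV(a)$.

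\begin{proposition}\label{prop:force}
Uniformly for $a\in J$,
\[
\cV(a)=4\pi^2m^2\tau^2\Big(\frac{\Lambda'(a)}{\cos a}+O(m^{-1/2})\Big).
\]
\end{proposition}

\begin{proof}
The support of $\dv Y$ lies at a fixed positive distance from $\gamma$. There \eqref{eq:sheets} gives, on each sheet,
\[
e^fdA=\big(1+\tau^2(\tfrac12|\nabla\Phi|^2-3\Phi^2)+\cO(\tau^{13/6})\big)\,d\mathrm{vol}.
\]
On this support $\Phi-\Phi_0$ has $H^1$ norm $O(\sqrt m)$, by Proposition~\ref{prop:green} and \eqref{eq:Pint}. Using \eqref{eq:Phi0} and $\int_{S^3}\dv Y=0$, we obtain
\begin{equation}\label{eq:V1}
\frac1{2\tau^2}\int_{\Sigma(a)}\dv Y\,e^fdA=\int_{S^3}\big(\tfrac12\Phi_0'^2-3\Phi_0^2\big)\dv Y+O(m^{3/2}).
\end{equation}

Let $T$ be the trace of $B$ on the normal planes of $\gamma$. Since $Y$ commutes with $K$ and $|K|=\ell$, we have $B(K,K)=\langle\nabla_YK,K\rangle=\eta\ell\ell'$. As $\dv Y=0$ on $\gamma$, it follows that
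\begin{equation}\label{eq:T}
\ell(a)T=-\eta(a)\ell'(a).
\end{equation}
For small $\rho$, the integral of $B(e_\phi,e_\phi)$ in $\phi$ is $\pi T+\cO(\rho)$. The region $\{\rho\leq2\delta\}$ has length $2\log(\delta/\tau)+O(1)$ in $s$, and $\rho\sech s=\tau$. Hence \eqref{eq:neck} gives
\begin{equation}\label{eq:V2}
\frac1{2\tau^2}\int_{\rho\leq2\delta}B(\nu',\nu')e^fdA=2\pi^2\ell(a)T\log(\delta/\tau)+O(m).
\end{equation}

On the two sheets $\nu'=-\tau\nabla\Phi+\cO(\tau^{7/6}/r)$. So their contribution to the same quantity is $\int_{\rho\geq2\delta}B(\nabla\Phi,\nabla\Phi)\,d\mathrm{vol}+o(1)$, where the integral is taken in $S^3$. We expand it by means of $\Phi=\Phi_0+\chi P+w$. On $\{\rho\geq2\delta\}$ the fields $\nabla\Phi_0$ and $\nabla(\chi P)$ have $L^2$ norm $O(m)$, by \eqref{eq:Phi0}--\eqref{eq:Pint} and $\log(1/\delta)\leq Cm$. The terms containing $\nabla w$ are therefore $O(m^{3/2})$. The mixed term in $\nabla\Phi_0$ and $\nabla(\chi P)$ is $O(m)$, by \eqref{eq:Pint} with $q=1$. In the term which is quadratic in $\nabla(\chi P)$, the region $\{\rho\geq\varepsilon\}$ contributes $O(m)$, and on $\{2\delta\leq\rho\leq\varepsilon\}$ we use \eqref{eq:Pnear}. The result is
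\begin{equation}\label{eq:V3}
\frac1{2\tau^2}\int_{\rho\geq2\delta}B(\nu',\nu')e^fdA=\int_{S^3}\eta'\Phi_0'^2+2\pi^2\ell(a)T\log(\varepsilon/\delta)+O(m^{3/2}).
\end{equation}

By Proposition~\ref{prop:green}, $\log(\varepsilon/\tau)=\Phi_0(a)+O(\sqrt m)$. Combining \eqref{eq:V1}--\eqref{eq:V3}, we find
\[
\frac{\cV(a)}{2\tau^2}=4\pi^2\int_0^{\pi/2}\Big((\eta p)'\big(\tfrac12\Phi_0'^2-3\Phi_0^2\big)-\eta'p\,\Phi_0'^2\Big)d\theta+2\pi^2\eta(a)\ell'(a)\Phi_0(a)+O(m^{3/2}).
\]
Put $E=p(\frac12\Phi_0'^2+3\Phi_0^2)$. For $\theta\neq a$, the equation of $\Phi_0$ gives $E'=-p'(\frac12\Phi_0'^2-3\Phi_0^2)$, so the integrand is $-(\eta E)'$. Since $\eta(a)p(a)=1$, the integral equals
\[
\frac12\big(\Phi_0'(a+)^2-\Phi_0'(a-)^2\big)=\frac{\ell^2(y\tilde y)'}{2p\,\omega}\Big|_{\theta=a}.
\]
Consequently
\[
\frac{\cV(a)}{2\tau^2}=\frac{2\pi^2\ell}{p\,\omega}\,(\ell y\tilde y)'\Big|_{\theta=a}+O(m^{3/2}).
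\]
The assertion follows because $\ell=m\sin\theta+O(m^{-1})$ in $C^1(J)$.
\end{proof}

By Lemma~\ref{lem:ode}, $\Lambda'(a_-)>0>\Lambda'(a_+)$. For large $m$, Proposition~\ref{prop:force} and \eqref{eq:mu} show that the continuous function $\mu$ changes sign on $J$. We choose a zero $a_m$ and put
\[
\Sigma_m=\Sigma(a_m),\qquad\tau_m=\tau(a_m).
\]
Then $\Sigma_m$ is a closed immersed $G_m$-invariant self-shrinker. Moreover $\Lambda'(a_m)=O(m^{-1/2})$, so that $a_m=a_*+O(m^{-1/2})$. Together with \eqref{eq:logtau}, this proves \eqref{eq:tau-intro}.

\section{Geometric conclusions}\label{sec:geometry}

From now on $a=a_m$ and $\tau=\tau_m$.

\subsection{Embeddedness and topology}

We show that $X_{bu}$ is an embedding for every $b\in[0,1]$. It suffices to work in the quotient by the circle. If two points have distance $d$ in the metric $ds^2+d\phi^2$, their images under $X_{\rm cat}$ are at least $c\tau\min(1,d)$ apart. On $\{\rho\leq4\delta\}$ the map $X_{bu}-X_{\rm cat}$ is $o(\tau)$ in $C^1$, so $X_{bu}$ is an embedding there. On $\{\rho\geq2\delta\}$ the two graphs are disjoint, since $\tau\Phi+bu>0$ by Proposition~\ref{prop:green}(3). Finally, $X_{bu}$ changes $\rho$ by $o(\tau)$, so the images of $\{\rho\leq2\delta\}$ and $\{\rho\geq4\delta\}$ are disjoint.

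Thus $\Sigma_m$ is embedded and isotopic to $X_0(M)$. Decreasing $a$ to $0$ in the parameterization of $\gamma$ gives an isotopy from $\gamma$ to the great circle $\{z_2=0\}$. So an isotopy of $S^3$ carries $\Omega=\{\rho\geq\tau\}$ to the solid torus $\{|z_1|^2\leq\frac12\}$. We have
\[
X_0(M)=\{(z,t):z\in\Omega,\ t^2=U(z)^2\}.
\]
The function $U^2$ is smooth on $\Omega$, positive in the interior, and vanishes to first order on the boundary. The functions with these properties form a convex set. Hence $X_0(M)$ is isotopic to $\{t^2+|z_1|^2=\frac12\}$, which is the boundary of a tubular neighborhood of the circle $\{z_1=0,\ t=0\}$. In particular $\Sigma_m$ is diffeomorphic to $S^1\times S^2$, and Theorem~\ref{thm:main}(2) holds.

The part of $\Sigma_m$ with $\rho\leq2\delta$ has area $\cO(\delta^2)$. The rest consists of two graphs over $\{\rho\geq2\delta\}$ with $C^1$ norm $\cO(\tau^{1/3})$. This proves Theorem~\ref{thm:main}(3).

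\subsection{The symmetry group}

Let $\Gamma\supset G_m$ be the group of Euclidean isometries preserving $\Sigma_m$. That $\Gamma\subset O(4)$ is seen as in \cite[Section~5]{Pa}. Indeed, if an element of $\Gamma$ sends $0$ to $v$, then \eqref{eq:shrinker} also holds with $X-v$ in place of $X$. So $v$ is everywhere tangent to $\Sigma_m$. At a maximum of $\langle X,v\rangle$ it is also normal, and hence $v=0$.

Let $G_m^0$ be the circle in \eqref{eq:G}. Since $m\geq2$, its centralizer in $O(4)$ is the diagonal torus $\mathbb T^2\subset U(2)$. An element $(e^{i\alpha_0},e^{i\beta_0})$ of $\mathbb T^2$ translates $x_2$ by $\varepsilon(\beta_0-m\alpha_0)$. By \eqref{eq:sheets} we have $|A|\lesssim\tau/r^2\leq\tau^{-1/3}$ on the sheets. Together with \eqref{eq:neck}, this shows that the $\Gamma$-invariant set $\{|A|\geq1/\tau\}$ is nonempty and lies over $\{\rho\leq2\tau\}$. So for an element of $\Gamma\cap\mathbb T^2$, the angle $\beta_0-m\alpha_0\in\R/2\pi\Z$ is within $4\tau/\varepsilon=o(1)$ of zero. These angles form a group, so they all vanish. Therefore $\Gamma\cap\mathbb T^2=G_m^0$.

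It follows that $G_m^0$ is a maximal torus of the identity component $\Gamma^0$ of the compact group $\Gamma$. If $\Gamma^0\neq G_m^0$, then $\Gamma^0$ is isomorphic to $SO(3)$ or $SU(2)$. In a faithful representation of these groups on $\R^4$, a maximal torus has weights $(1,0)$ or $(1,1)$, which is impossible for $m\geq2$. Hence $\Gamma^0=G_m^0$. Every element of $\Gamma$ now acts on $G_m^0$ by the identity or by inversion. So either the element itself or its product with $\iota$ lies in $\Gamma\cap\mathbb T^2$, and $\Gamma=G_m$.

This completes the proof of Theorem~\ref{thm:main}. Corollary~\ref{cor:infinite} follows, since the groups $G_m$ are pairwise nonconjugate and contain no copy of $SO(3)$.

\subsection{Entropy}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
All integrals are over $\Sigma_m$ with respect to $dA$. Recall that $|t|\lesssim\tau$ and $\int(1-\nu_t^2)\lesssim\tau^2$. Taking $Y=t\partial_t$ in \eqref{eq:first} gives $\int(1-\nu_t^2+tf')e^f=0$, and therefore
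\[
\int(1-\nu_t^2)=6\int t^2+\cO(\tau^3).
\]
Put $\hat\nu=\pm\nu_t$ on $M_\pm$. Then
\begin{equation}\label{eq:Aexp}
\cA(\Sigma_m)=\int(1-3t^2)+\cO(\tau^3)=\int\hat\nu+\frac12\int(1-\hat\nu)^2+\cO(\tau^3).
\end{equation}

On $M_\pm$, the form $\hat\nu\,dA$ is the pullback of the volume form of $S^3$. For $X_0$, its integral over $M_\pm$ is the volume of $\{\rho\geq\tau\}$. By Stokes' theorem, passing from $X_0$ to $X_u$ changes the integral by the volume swept out by the boundary, which is $\cO(\tau^{13/6})$. Hence
\[
\int\hat\nu=4\pi^2-(4\pi^2+o(1))\,\ell(a)\tau^2.
\]

In the second integral of \eqref{eq:Aexp}, the sheets contribute $\cO(\tau^4/\delta^2)=\cO(\tau^{8/3})$. On the neck, \eqref{eq:neck} shows that $1-\hat\nu\leq C\sech^2s$ and that $\hat\nu\to\tanh|s|$. By dominated convergence,
\[
\frac1{2\ell(a)\tau^2}\int(1-\hat\nu)^2\longrightarrow2\pi^2\int_\R(1-\tanh|s|)^2\cosh^2s\,ds=2\pi^2.
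\]
Thus $\cA(\Sigma_m)=2\pi^2\big(2-(1+o(1))\ell(a)\tau^2\big)$. The theorem follows from \eqref{eq:area} and $\ell(a_m)/m\to\sin a_*$.
\end{proof}

\section{The Morse index}\label{sec:index}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
By \eqref{eq:neck} and \eqref{eq:sheets}, the maximum of $|A|$ in the product metric is $(\sqrt2+o(1))/\tau$. The Euclidean metric is a fixed conformal multiple of the product metric and $|t|=o(1)$, so the curvature bounds follow.

By \eqref{eq:area}, $\ind(\Sigma_m)$ is the index of the second variation of $\cA$,
\[
\mathcal B(\varphi)=\int_{\Sigma_m}\Big(|\nabla\varphi|^2-\big(|A|^2+2|\nu'|^2-f''(t)\nu_t^2\big)\varphi^2\Big)e^fdA.
\]
The dilates of $\Sigma_m$ by $\tau^{-1}$ about a point of $\gamma\times\{0\}$ converge, locally in $C^2$, to the product of a catenoid and a line. The catenoid is unstable, because $\cL_0\sech s=\sech s$, and hence so is the product. Thus there are a constant $C_0$ and, for all large $m$, a function $\varphi$ with $\mathcal B(\varphi)<0$ which is supported within distance $C_0\tau$ of the given point.

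The curve $\gamma$ has length at least $cm$, and its intersection with any ball of radius $3C_0\tau$ has length at most $C\tau$. It therefore contains $cm/\tau$ points at mutual distance at least $3C_0\tau$. The corresponding translates of $\varphi$ under $G_m^0$ have disjoint supports, which proves the lower bound.

The mean curvature of $\Sigma_m$ in $S^3\times\R\subset\R^5$ is uniformly bounded. The Michael--Simon inequality \cite{MS} therefore gives
\[
\|\varphi\|_{L^6}^2\leq C_1\int_{\Sigma_m}(|\nabla\varphi|^2+\varphi^2)\,dA
\]
with $C_1$ independent of $m$. We use the Cwikel--Lieb--Rozenblum bound in the following form \cite{LY,LS}: on a closed three-manifold with this Sobolev inequality, the operator $-\Delta+1-V$ with $V\geq0$ has at most $C(C_1)\int V^{3/2}$ negative eigenvalues. Since $\frac12\leq e^f\leq1$ on $\Sigma_m$, we conclude that
\[
\ind(\Sigma_m)\leq C\int_{\Sigma_m}(1+|A|^3)\,dA.
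\]
The area is bounded. By \eqref{eq:neck}, the neck contributes at most $Cm\tau^{-1}\int\sech^4s\,ds$ to $\int|A|^3$. By \eqref{eq:sheets}, the sheets contribute $\cO(\tau^3/\delta^4)=o(1)$. This proves the upper bound.
\end{proof}

\end{document}
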